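\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,mathrsfs,amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathscr H}
\newcommand{\bc}{\mathbf c}
\newcommand{\one}{\mathbf 1}
\newcommand{\ez}{\epsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{The regularity threshold for Serrin's overdetermined theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that Serrin's theorem, in its weak formulation, holds for every bounded domain of $\R^3$ whose boundary is the graph of a continuous $W^{1,q}$ function with $q>1$. No bound on the density of the perimeter is assumed. The exponent is sharp: in every dimension $n\ge3$ the theorem fails for star-shaped domains of class $W^{1,1}$, with any prescribed modulus of continuity weaker than Lipschitz. In fact, for every $n\geq 2$ and every smooth uniformly convex anisotropy, every smooth bounded domain can be deformed by an arbitrarily small homeomorphism into one on which the overdetermined system is solvable. Rigidity rests on a new divergence identity for harmonic gradients in $\R^3$, and flexibility on a corrugation scheme that almost conserves an entropy.
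\end{abstract}
\maketitle

\section{Introduction}
By the theorem of Serrin \cite{S1971} and Weinberger \cite{W1971}, balls are the only bounded $C^2$ domains $\Omega\subset\R^n$ on which one can solve
$$-\Delta u=1\ \text{ in }\Omega,\qquad u=0\ \text{ and }\ \partial_\nu u=-\bc\ \text{ on }\partial\Omega$$
with a constant $\bc>0$. On a domain of finite perimeter, with reduced boundary $\partial^*\Omega$ and outer normal $\nu$ (see \cite{M2012}), the system takes the form
\begin{equation}\label{weak}
u\in W^{1,2}(\R^n),\quad u=0\ \text{ a.e. in }\R^n\setminus\Omega,\quad \Delta u=\bc\,\cH^{n-1}|_{\partial^*\Omega}-\one_\Omega\,dx .
\end{equation}
We study where rigidity is lost between these two classes, and what takes its place.

\subsection{Serrin's theorem below Lipschitz regularity}
Vogel \cite{V1992} treated $C^1$ domains. Prajapat \cite{P1998}, answering a question of Berestycki, allowed one exceptional boundary point. Figalli and Zhang \cite{FZ2025} proved that a bounded indecomposable set of finite perimeter which admits a solution of \eqref{weak} is a ball, provided that
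\begin{equation}\label{density}
\cH^{n-1}(\partial^*\Omega\cap B_r(x))\le Cr^{n-1}\qquad\text{for }x\in\partial^*\Omega,\ 0<r<1 .
\end{equation}
This covers Lipschitz domains, for which other proofs were found by Dong and Zhang \cite{DZ2025} and by Domingo-Pasarin and Ros-Oton \cite{DR2026}.

Zhang \cite{Z2026} then showed that \eqref{density} cannot simply be dropped. Among rectifiable Jordan domains in the plane, he proved rigidity in the Smirnov class and found counterexamples outside it. For $n\ge3$ he constructed axially symmetric counterexamples homeomorphic to $\mathbb B^2\times\mathbb S^{n-2}$. These results do not decide what happens for $n\geq3$ when the boundary is a non-Lipschitz graph, or when $\Omega$ is a topological ball.

We call a bounded domain $\Omega$ a \emph{$W^{1,q}$ graph domain} if one of the following holds:
\begin{itemize}
\item[(a)] near each boundary point, after a rotation, $\Omega$ is the region above the graph of a continuous function of class $W^{1,q}$;
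\item[(b)] $\Omega=\Omega_\rho:=\{r\vartheta:\vartheta\in\mathbb S^{n-1},\ 0\le r<\rho(\vartheta)\}$ for a positive continuous $\rho\in W^{1,q}(\mathbb S^{n-1})$.
\end{itemize}
For $q=\infty$ these are the Lipschitz domains. For $q<\infty$ they need not satisfy \eqref{density}.

\begin{thm}\label{rigid}
Let $\Omega\subset\R^3$ be a $W^{1,q}$ graph domain with $q>1$. If \eqref{weak} has a solution, then $\Omega$ is a ball.
\end{thm}

The exponent is optimal. By a \emph{modulus} we mean a nondecreasing $\omega\colon(0,\infty)\to(0,\infty)$ with $\omega(r)/r\to\infty$ as $r\to0$, however slowly. We write
$$\|f\|_\omega=\sup|f|+\sup_{x\ne y}\frac{|f(x)-f(y)|}{\omega(|x-y|)} .$$

\begin{thm}\label{star}
Let $n\ge3$, let $\rho_0\in C^\infty(\mathbb S^{n-1})$ be positive, let $\omega$ be a modulus and let $\eta>0$. There is a positive continuous $\rho\in W^{1,1}(\mathbb S^{n-1})$ with $\|\rho-\rho_0\|_\omega\le\eta$ such that \eqref{weak} has a solution on $\Omega_\rho$.
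\end{thm}

Thus \emph{in $\R^3$, Serrin's theorem holds for $W^{1,q}$ graph domains if and only if $q>1$}. Moreover, for every $n\ge3$, the Lipschitz condition on $\rho$ cannot be replaced by any weaker modulus of continuity.

Nor can the exceptional point in Berestycki's question be enlarged to a closed set of zero area.

\begin{thm}\label{classical}
Let $n\ge2$ and let $F$ be a compact subset of a bounded domain $\Omega_0\subset\R^n$. There are a domain $\Omega$ with $F\subset\Omega\subset\Omega_0$, a continuous solution $u$ of \eqref{weak}, and a compact set $S\subset\partial\Omega$ with $\cH^{n-1}(S)=0$, such that $\partial\Omega\setminus S$ is an analytic hypersurface, $u$ is smooth up to it, and $\partial_\nu u=-\bc$ on it.
\end{thm}

\subsection{Wulff potentials and flexibility}
Let $H$ be a Wulff potential, that is, a convex, positively $1$-homogeneous function which is positive away from $0$. Set $V=\frac12H^2$ and $\Delta_Hu=\dv(DV(Du))$. We assume throughout that $V$ is smooth, with $D^2V>0$, on $\R^n\setminus\{0\}$. The anisotropic system is
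\begin{equation}\label{wulff}
u\in W^{1,2}(\R^n),\quad u=0\ \text{ a.e. in }\R^n\setminus\Omega,\quad \Delta_Hu=\bc\,H(-\nu)\cH^{n-1}|_{\partial^*\Omega}-\one_\Omega\,dx .
\end{equation}
Dong and Zhang \cite{DZ2025} conjectured that only Wulff shapes admit a solution, among indecomposable sets of finite perimeter or at least among Lipschitz domains. Rigidity for Lipschitz domains, and for some rougher ones, was obtained in \cite{FZ2026}. For sets of finite perimeter, \cite{Z2026} disproves the Euclidean case. We show that, for every $H$ as above, \eqref{wulff} restricts neither the shape nor the topology of $\Omega$.

Let $u_\Omega\in W^{1,2}_0(\Omega)$ denote the solution of $-\Delta_Hu=1$ in $\Omega$. Let $\Sigma$ be the boundary of a smooth bounded domain, and let $I\ni0$ be an open interval such that $(y,s)\mapsto y+s\nu_\Sigma(y)$ is an embedding of $\Sigma\times I$. The \emph{normal graph domain} of a continuous $\rho\colon\Sigma\to I$ is the domain bounded by $\{y+\rho(y)\nu_\Sigma(y)\}$. Any smooth bounded domain is a normal graph domain over its own boundary.

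\begin{thm}\label{flex}
Let $n\ge2$, let $\Omega_0\subset\R^n$ be a smooth bounded domain, and let
\begin{equation}\label{short}
0<\bc<\min_{\partial\Omega_0}H(Du_{\Omega_0}).
\end{equation}
For every modulus $\omega$ and every $\eta>0$ there is a homeomorphism $\Phi$ of $\R^n$ with
$$\|\Phi-\mathrm{id}\|_\omega+\|\Phi^{-1}-\mathrm{id}\|_\omega\le\eta$$
such that $\Omega=\Phi(\Omega_0)$ has the following properties.
\begin{enumerate}
\item $\Omega$ has finite perimeter, and $u_\Omega$ is continuous and solves \eqref{wulff}.
\item $\cH^{n-1}(\partial\Omega\setminus\partial^*\Omega)=0$, and $\cH^{n-1}(\partial\Omega\cap B_r(x))\le Cr^{n-2}\omega(r)$ for $x\in\partial\Omega$ and $0<r<1$.
\item If $n\ge3$ and $\Omega_0$ is the normal graph domain of a smooth $\rho_0$, then $\Omega$ is the normal graph domain of a continuous $\rho\in W^{1,1}(\Sigma)$ with $\|\rho-\rho_0\|_\omega\le\eta$.
\end{enumerate}
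\end{thm}

Theorem~\ref{star} is the case $H=|\cdot|$, $\Sigma=\mathbb S^{n-1}$, $I=(-1,\infty)$.

\begin{rem}
We add some comments on the scope of these results.
\begin{enumerate}
\item By Theorem~\ref{flex}(2), the constant in \eqref{density} cannot be replaced by $\omega(r)/r$ for any modulus $\omega$.
\item Condition \eqref{short} is necessary, up to the case of equality; see Remark~\ref{necessary}.
\item Theorem~\ref{star} is false for $n=2$. A star-shaped rectifiable Jordan domain is a Smirnov domain, so \cite[Theorem 1.1]{Z2026} applies to it.
\item Our examples are graphs in polar or normal coordinates; we do not claim that they satisfy (a). Theorem~\ref{rigid} is proved only for the Laplacian, and we do not determine the critical Sobolev exponent for $n\ge4$.
\end{enumerate}
\end{rem}

\subsection{Pseudospheres and the entropy of the Neumann data}
Both proofs revolve around $\log|Du|$. For a planar harmonic function it is harmonic away from critical points. This underlies the non-Smirnov domains of \cite{KL1937,DSS1966}.

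In $\R^3$ one has instead $\Delta\log|Du|=-2\mathcal K$, where $\mathcal K$ is the Gauss curvature of the level sets; compare \cite{St2022}. The least subharmonic power of $|Du|$ is $|Du|^{1/2}$ \cite{SW1960}, and Wolff's examples \cite{W1995} show that the planar theory really breaks down. Our observation is that, if $Du$ stays in a half-space, the curvature term can be removed by a bounded correction of $\log|Du|$ together with the divergence of a field tangent to the level sets. Such a divergence vanishes when tested against functions of $u$. This lets us pass from an arbitrarily small power of $|Du|$ to a power above $1/2$.

The idea of roughening a boundary where the gradient is too large, while controlling the entropy $\int_{\partial\Omega}|Du|\log|Du|$, is due to Lewis and Vogel \cite{LV1991}. They used bumps supplied by \cite{W1995} to construct pseudospheres for harmonic measure. We use one-dimensional corrugations, in the spirit of Nash \cite{N1954}. For these, the entropy is controlled by three conservation laws, valid for every $H$. When $n\ge3$ their direction can be chosen so that a graph remains a graph. The convergence of the perimeters, which \cite{Z2026} names as the obstacle to an iterative construction, follows from lower semicontinuity and the rapid growth of the frequencies.

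Theorem~\ref{rigid} is proved in Section~\ref{sec:rigid}. Section~\ref{sec:prelim} describes the effect of one corrugation, and Section~\ref{sec:flex} iterates it to prove Theorem~\ref{flex}. Theorem~\ref{classical} is deduced in the Appendix.

\section{Proof of Theorem~\ref{rigid}}\label{sec:rigid}
In this section $\Omega$ and $u$ are as in Theorem~\ref{rigid}, and
$$\sigma=\cH^2|_{\partial^*\Omega},\qquad g=|Du|,\qquad d(x)=\dist(x,\partial\Omega),\qquad\gamma=\min\{q-1,\tfrac12\}.$$
The letters $C$ and $\kappa$ denote large and small positive constants, which may depend on $\Omega$ and $q$.

Translating or dilating inwards shows that $u\in W^{1,2}_0(\Omega)$. Hence $u$ is positive, bounded and smooth in $\Omega$, and $g\le C/d$. By \eqref{weak}, $u+|x|^2/6$ is subharmonic in $\R^3$.

For $y\in\partial^*\Omega$ put
$$M_r(y)=\sup_{0<s\le r}s^{-2}\sigma(B_s(y)).$$
By De Giorgi's theorem, $M_r(y)\searrow\pi$ as $r\searrow0$. In a chart with graph function $\phi$, the projection of $\sigma$ has density comparable to $1+|D\phi|$. So $M_1$ is dominated by a multiple of the Hardy--Littlewood maximal function of $1+|D\phi|$, which lies in $L^{1+\gamma}$. The same holds in polar coordinates. By H\"older's inequality,
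\begin{equation}\label{Mint}
\int M_1^\gamma\,d\sigma<\infty .
\end{equation}

Every point is a Lebesgue point of a locally bounded subharmonic function, and $u$ vanishes on a set of density $\frac12$ at $y\in\partial^*\Omega$. Therefore the mean of $u$ over $\partial B_s(y)$ tends to $0$ with $s$. Its derivative in $s$ is $\Delta u(B_s(y))/(4\pi s^2)\le\bc M_s(y)/(4\pi)$. The mean value inequality now gives, with an absolute constant $C$,
\begin{equation}\label{growth}
\sup_{\Omega\cap B_r(y)}u\le C\big(\bc\,rM_{2r}(y)+r^2\big).
\end{equation}

We first estimate the gradient on the layers $L_\delta=\{\delta<u<2\delta\}$. Testing the equation with $\min\{(u-\delta)_+,\delta\}$ gives
\begin{equation}\label{flux}
\frac1\delta\int_{L_\delta}g^2\,dx\le|\Omega| .
\end{equation}

\begin{lem}\label{layer}
There is $K\ge1$ such that the quantity
$$\frac1\delta\int_{L_\delta}g^2\,(g^\gamma-K^\gamma)_+\,dx$$
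is finite for $0<\delta\le1$ and tends to $0$ as $\delta\to0$.
\end{lem}
\begin{proof}
We claim that, for some $C_0\geq1$ and all $\lambda\ge C_0$,
\begin{equation}\label{weaktype}
\frac1\delta\int_{L_\delta\cap\{g>\lambda\}}g^2\,dx\le C_0\,\sigma(\{C_0M_\delta\ge\lambda\}).
\end{equation}
Take $K=4C_0$ and integrate \eqref{weaktype} against $\gamma\lambda^{\gamma-1}d\lambda$ over $(K,\infty)$. This bounds the quantity in the lemma by $C_0\int((C_0M_\delta)^\gamma-K^\gamma)_+\,d\sigma$. The lemma then follows from \eqref{Mint} and dominated convergence.

To prove the claim, let $r=\Lambda\delta/\lambda$, where $\Lambda$ is a large absolute constant and $\lambda\ge8\Lambda$. Thus $8r\le\delta\le1$. Cover $L_\delta$ by balls $B_r(x_i)$, $x_i\in L_\delta$, such that the balls $B_{4r}(x_i)$ have bounded overlap. If $y\in\partial^*\Omega\cap B_{4r}(x_i)$, then \eqref{growth} gives $\delta<u(x_i)\le CrM_\delta(y)$, so $C\Lambda M_\delta(y)\ge\lambda$. It therefore suffices to show, for each of these balls, that
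\begin{equation}\label{local}
\int_{B_r\cap L_\delta\cap\{g>\lambda\}}g^2\,dx\le C\delta\,\sigma(B_{4r}).
\end{equation}

In $B_{4r}$ write $u=h+v-w$, where $h$ is harmonic and $v,w\in W^{1,2}_0(B_{4r})$ solve $-\Delta v=\one_\Omega$ and $-\Delta w=\bc\sigma$. All three functions are nonnegative, and
$$v\le\delta,\qquad|Dv|\le Cr\le C\delta/r,\qquad\int_{B_{4r}}w\,dx\le Cr^2\sigma(B_{4r}).$$
Let $\eta$ be a cutoff between $B_r$ and $B_{2r}$. By Harnack's inequality, either $h\le C\delta$ on $B_{3r}$, or $h\ge4\delta$ on $B_{3r}$.

In the first case put $z=w$. Then $z\le h+v\le C\delta$ on $B_{3r}$. If $\Lambda$ is large, then $|Dh|+|Dv|\le C\delta/r\le\lambda/2$ on $B_r$. Hence $g\le2|Dz|$ on $B_r\cap\{g>\lambda\}$.

In the second case put $z=(2\delta-u)_+$. Then $z\le2\delta$ and $z\le w$ on $B_{3r}$, and $g=|Dz|$ on $L_\delta$.

Test with $\eta^2z$ the equation for $w$ in the first case, and the equation for $u$ in the second. In both cases $\int Dz\cdot D(\eta^2z)\,dx\le C\delta\sigma(B_{4r})$. Hence
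$$\int_{B_r}|Dz|^2\,dx\le C\delta\sigma(B_{4r})+\frac C{r^2}\int_{B_{2r}}z^2\,dx\le C\delta\sigma(B_{4r})+\frac{C\delta}{r^2}\int_{B_{4r}}w\,dx\le C\delta\sigma(B_{4r}).$$
This gives \eqref{local}.
\end{proof}

We do not yet know that $u$ is continuous up to $\partial\Omega$. The next lemma replaces continuity when we integrate by parts.

\begin{lem}\label{thin}
For $0<\delta\le1$ one has $|\{u>\delta\}\cap\{d<2r\}|=o(r^{2+\gamma})$ as $r\to0$.
\end{lem}
\begin{proof}
Let $p=2+\gamma$. By \eqref{flux} and Lemma~\ref{layer}, $z=\min\{(u-\delta/2)_+,\delta/2\}$ belongs to $W^{1,p}(\R^3)$. Since $\Omega$ is a graph domain, every small sphere centered at a point $y\in\partial\Omega$ meets the open set $\R^3\setminus\overline\Omega$, where $z=0$. As $p>2$, Morrey's inequality on these two-dimensional spheres gives
$$\int_{B_{3r}(y)}z^p\,dx\le Cr^p\int_{B_{3r}(y)}|Dz|^p\,dx .$$
Summing over a cover with bounded overlap, we obtain
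$$\int_{\{d<2r\}}z^p\,dx\le Cr^p\int_{\Omega\cap\{d<3r\}}|Dz|^p\,dx=o(r^p).$$
Since $z=\delta/2$ on $\{u>\delta\}$, the lemma follows.
\end{proof}

The graph property also confines large gradients to a neighborhood of a half-space.

\begin{lem}\label{direction}
Let $y\in\partial\Omega$ and $\ez>0$. There are a ball $B$ centered at $y$, a unit vector $e$ and a number $g_0\ge1$ such that $e\cdot Du\ge-\ez g$ in $B\cap\Omega\cap\{g\ge g_0\}$.
\end{lem}
\begin{proof}
In case (a), let $e$ be the vertical direction and $u_t=u(\cdot+te)$. For a small ball $B$ and small $t>0$, the function $u-u_t$ is harmonic in $2B\cap\Omega$, and $z=(u-u_t)_+$ satisfies $0\le z\le u$. Test with $\varphi\min\{z/s,1\}$, where $0\le\varphi\in C_c^\infty(2B)$, and let $s\to0$. This shows that $z$ is subharmonic in $2B$. Hence $\sup_Bz\le C\|u-u_t\|_{L^2}\le Ct$, and so $e\cdot Du\ge-C$ in $B\cap\Omega$.

In case (b), the comparison principle gives $t^{-2}u(tx)\le u(x)$ for $t\ge1$. Thus $x\cdot Du\le2u\le C$. With $e=-y/|y|$ we get $|y|\,e\cdot Du\ge-C-|x-y|\,g$.

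In both cases it suffices to take $B$ small and $g_0$ large.
\end{proof}

We come to the main identity. Fix a unit vector $e$. Where $g>0$, set
$$N=\frac{Du}g,\qquad\mu=e\cdot N,\qquad\tau=e-\mu N,\qquad T=(\dv N)\,\tau-(\tau\cdot D)N .$$
Note that $T\cdot Du=0$ and $|T|\le C|D^2u|/g$. Where moreover $\mu>-1$, set
$$f=\log\frac g{1+\mu}+\frac\mu6,\qquad p=p(\mu)=\frac1{1+\mu}-\frac16,$$
so that $Df=D\log g-p\,D\mu$.

\begin{lem}\label{identity}
There are $\ez\in(0,\frac12)$, $\kappa$ and $C$, depending only on $\gamma$, such that
$$\dv(Df-2pT)+\beta\,Df\cdot(Df-2pT)\ge\frac{\kappa|D^2u|^2-C}{g^2}$$
for all $\beta\in[\gamma,\frac23]$, at every point of $\Omega$ where $g>0$ and $\mu\ge-\ez$.
\end{lem}
\begin{proof}
Let $A=D^2u/g$ and $\ell=\log g$. At the given point choose an orthonormal basis with $e_3=N$ and $\tau=|\tau|e_1$, where $|\tau|^2=1-\mu^2$. The matrix $DN$ is then $A$ with its last row replaced by zero, and
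$$D\ell=(A_{13},A_{23},A_{33}),\qquad D\mu=|\tau|(A_{11},A_{12},A_{13}),\qquad T=|\tau|(A_{22},-A_{12},0).$$
Put $\mathcal K=A_{11}A_{22}-A_{12}^2$ and $b=|\tau|(A_{22}A_{13}-A_{12}A_{23})$. Then
$$T\cdot D\ell=b,\qquad T\cdot D\mu=|\tau|^2\mathcal K .$$

To compute $\dv T$, write $T=Y-\mu Z$ with
$$Y=(\dv N)e-(e\cdot D)N,\qquad Z=(\dv N)N-(N\cdot D)N .$$
We have $\dv Y=0$, $\dv Z=(\dv N)^2-\tr((DN)^2)=2\mathcal K$ and $Z\cdot D\mu=b$. Therefore
$$\dv T=-2\mu\mathcal K-b .$$
The components of $Du$ are harmonic, and in particular so is $g\mu$. This gives
$$\Delta\ell=|A|^2-2|D\ell|^2,\qquad\Delta\mu=-2D\ell\cdot D\mu-\mu|DN|^2 .$$

It follows that $Q_0=\dv(Df-2pT)$ and $Q_1=Df\cdot(Df-2pT)$ are quadratic forms in the symmetric matrix $A$, with coefficients continuous in $\mu\in(-1,1]$. Recall that $\tr A=-1/g$. By continuity and Young's inequality, it suffices to prove that $Q_0+\beta Q_1$ is positive definite on traceless matrices for $\mu\in[0,1]$ and $\beta\in[\gamma,\frac23]$. For this it is enough to show that $Q_0\ge0$ and that $Q_0+\frac23Q_1$ is positive definite.

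Let $\tr A=0$. Then $|A|^2-2|D\ell|^2=-2\mathcal K$ and $D\ell\cdot D\mu=-b$. All the terms containing $b$ cancel, and we find
\begin{align*}
Q_0&=\mu p|DN|^2-p'|D\mu|^2+2\big(2\mu p-p'|\tau|^2-1\big)\mathcal K,\\
Q_1&=|D\ell|^2+p^2|D\mu|^2+2p^2|\tau|^2\mathcal K .
\end{align*}
Set $P=\mu p$, $R=\frac1{1+\mu}-\frac\mu6$ and $z=p^2|\tau|^2$. Since $-p'|\tau|^2=\frac{1-\mu}{1+\mu}$, these formulas become
\begin{align*}
Q_0&=R(A_{11}^2+A_{12}^2+A_{13}^2)+P(A_{12}^2+A_{22}^2+A_{23}^2)-\tfrac23\mu(A_{11}A_{22}-A_{12}^2),\\
Q_1&=(A_{11}+A_{22})^2+A_{13}^2+A_{23}^2+z(A_{11}^2+2A_{11}A_{22}+A_{13}^2-A_{12}^2).
\end{align*}
For $\mu\in[0,1]$ we have $\frac13\le p\le\frac56$, $R\ge p$ and $z\le p^2$. Thus $PR\ge\mu/9\ge(\mu/3)^2$, and so $Q_0\ge0$.

In $Q_0+\frac23Q_1$ the coefficients of $A_{13}^2$ and $A_{23}^2$ are positive, and that of $A_{12}^2$ is $1+\frac\mu3-\frac23z>0$. With $m=\frac23(1+z)$, the remaining form in $(A_{11},A_{22})$ has the matrix
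$$\begin{pmatrix}R+m&m-\mu/3\\ m-\mu/3&P+2/3\end{pmatrix}.$$
Its determinant is at least $\frac23(R+m)-m^2=\frac23(R-mz)$. This is positive, because
$$mz\le\tfrac23p^2(1+p^2)\le\tfrac{305}{324}\,p<R.\qedhere$$
\end{proof}

We shall use two cutoffs. For $0<\delta\le1$, let $\psi=\psi_\delta$ be smooth, with $\psi=0$ on $[0,\delta]$, $\psi'=1$ on $[2\delta,\infty)$ and $0\le\psi''\le2/\delta$. Let $\zeta_r=\min\{(d/r-1)_+,1\}$ in $\Omega$. Below, $\psi$ and its derivatives are evaluated at $u$.

\begin{prop}\label{hessian}
One has $\displaystyle\int_\Omega u\,(1+g)^{-4/3}|D^2u|^2\,dx<\infty$.
\end{prop}
\begin{proof}
It suffices to prove integrability near each $y\in\partial\Omega$. Take $\ez$ from Lemma~\ref{identity}, and then $B$, $e$, $g_0$ from Lemma~\ref{direction}. Write $E=|D^2u|^2/(1+g^2)$.

\emph{Step 1: a test function.} For $\Lambda\ge1$ define $\chi=\chi_\Lambda$ by
$$\chi(-\infty)=0,\qquad\chi'(s)=\big(e^{-2s/3}+\Lambda^{-1}e^{-\gamma s}\big)^{-1}.$$
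Then $\gamma\le\chi''/\chi'\le\frac23$, and hence $\gamma\le\chi'/\chi\le\frac23$. In what follows, constants without the subscript $\Lambda$ do not depend on $\Lambda$. In $B\cap\{g>g_0\}$ we have $|f-\log g|\le C$ and $\chi(f)\le Cg^{2/3}$. There, Lemma~\ref{identity} with $\beta=\chi''(f)/\chi'(f)$ gives
\begin{equation}\label{high}
\dv\big(D[\chi(f)]-2\chi'(f)pT\big)\ge\kappa\chi(f)E-C .
\end{equation}

For moderate gradients we use $\Theta_0=(1+g^2)^{1/3}$. A traceless symmetric $3\times3$ matrix $A$ satisfies $|A\xi|^2\le\frac23|A|^2|\xi|^2$. Since $\Delta u=-1$, it follows that
\begin{equation}\label{low}
\Delta\Theta_0=\frac23(1+g^2)^{-2/3}\Big(|D^2u|^2-\frac43\,\frac{|D^2u\,Du|^2}{1+g^2}\Big)\ge\kappa\Theta_0E-C .
\end{equation}

To join the two functions, let $\alpha=\alpha(\log g)\in[0,1]$ be smooth, equal to $0$ for $g\le2g_0$ and to $1$ for $g\ge g_1$. Put
$$\Theta=(1-\alpha)\Theta_0+\alpha\chi(f),\qquad W=D\Theta-2\alpha\chi'(f)pT .$$
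If $\Lambda\ge g_1$, then $\chi(f)$ and $\Theta_0$ are comparable on $\{g_0\le g\le g_1\}$, with constants independent of $g_1$. So the terms of $\dv W$ in which $\alpha$ is differentiated are bounded by $C(|\alpha'|+|\alpha''|)\Theta E$. Taking $g_1$ large, we can make $|\alpha'|+|\alpha''|$ so small that these terms are absorbed by \eqref{high} and \eqref{low}.

With $g_1$ so fixed and $\Lambda\geq g_1$, we have in $B\cap\Omega$
\begin{equation}\label{W}
\dv W\ge\kappa\Theta E-C,\qquad|W|\le C\Theta\sqrt E,\qquad W\cdot Du=D\Theta\cdot Du,
\end{equation}
and
\begin{equation}\label{Theta}
\Theta\le C(1+g)^{2/3},\qquad\Theta\le C_\Lambda(1+g)^\gamma,\qquad\lim_{\Lambda\to\infty}\Theta\ge\kappa(1+g)^{2/3}.
\end{equation}

\emph{Step 2: integration.} Let $\eta\in C_c^\infty(B;[0,1])$ equal $1$ near $y$, and put $\varphi=\eta\zeta_r$. By the last relation in \eqref{W},
$$\int_\Omega\varphi^2\psi\dv W=\int_\Omega\Theta\big(\varphi^2(\psi''g^2-\psi')+2\varphi\psi'D\varphi\cdot Du\big)-2\int_\Omega\varphi\psi\,D\varphi\cdot W .$$
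The other two relations and Young's inequality yield
$$\int_\Omega\varphi^2\psi\Theta E\le C+C\int_\Omega\eta^2\Theta\psi''g^2+C\int_{\{u>\delta\}}\Theta\big(g|D\varphi|+|D\varphi|^2\big).$$

In the last integral, the terms with $D\eta$ are at most $C\int_\Omega(1+g)^{5/3}\le C$. Since $g\le C/d$, those with $D\zeta_r$ are at most $C_\Lambda r^{-2-\gamma}|\{u>\delta\}\cap\{d<2r\}|$. This tends to $0$ with $r$ by Lemma~\ref{thin}.

Next, \eqref{Theta} gives $\Theta\le C+C_\Lambda(g^\gamma-K^\gamma)_+$. By \eqref{flux} and Lemma~\ref{layer},
$$\limsup_{\delta\to0}\int_\Omega\eta^2\Theta\psi''g^2\le C,$$
with $C$ independent of $\Lambda$. Let $r\to0$, then $\delta\to0$, then $\Lambda\to\infty$. Fatou's lemma gives $\int_\Omega\eta^2u(1+g)^{2/3}E\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
We show that $g$ is bounded. The field $Du+x/3$ is the gradient of a harmonic function. So, by the computation in \eqref{low}, the function $U=(1+|Du+x/3|^2)^{1/3}$ is subharmonic in $\Omega$. Proposition~\ref{hessian} gives
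\begin{equation}\label{Uint}
\int_\Omega u\,\frac{|DU|^2}U\,dx<\infty .
\end{equation}
Choose $K'$ such that $U\le K'$ wherever $g\le2K$. Let $G$ be smooth and convex, with $0\le G'\le1$, and vanishing exactly on $(-\infty,K']$. Cutting off $G'$ smoothly between $j$ and $2j$ produces bounded nondecreasing functions $G_j$ with $G_j=G$ on $[0,j]$ and $G_j''(s)\ge-Cs^{-1}\one_{\{s\ge j\}}$. Thus $v=G_j(U)$ satisfies
$$\Delta v\ge-C\,\one_{\{U\ge j\}}\,|DU|^2/U .$$
Multiply by $\zeta_r^2\psi$ and integrate by parts as in Step 2 above. The terms with $D\zeta_r$ are bounded by
$$C_j\int_{\{u>\delta\}}(g+u|Dv|)\,|D\zeta_r| .$$
They tend to $0$ with $r$ by Lemma~\ref{thin}, since $g$ and $u|Dv|$ belong to $L^2(\Omega)$. Hence
$$\int_\Omega v\psi'\le\int_\Omega v\psi''g^2+C\int_{\{U\ge j\}}u\,\frac{|DU|^2}U .$$
As $v\le C_j(g^\gamma-K^\gamma)_+$, the first term on the right tends to $0$ with $\delta$ by Lemma~\ref{layer}. The second tends to $0$ as $j\to\infty$ by \eqref{Uint}. Therefore $\int_\Omega G(U)=0$, that is, $U\le K'$.

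So $u$ is Lipschitz in $\R^3$. Testing \eqref{weak} with a cutoff between $B_r(x)$ and $B_{2r}(x)$ gives \eqref{density}. A connected open set of finite perimeter is indecomposable, and the theorem of \cite{FZ2025} quoted in the Introduction shows that $\Omega$ is a ball.
\end{proof}

\section{Preliminaries for the anisotropic construction}\label{sec:prelim}
From now on $n\geq2$ is arbitrary. In this section $\Omega$ is a smooth bounded domain with inner unit normal $N=-\nu$, and $u=u_\Omega$ is extended by zero.

The map $DV$ is Lipschitz and strongly monotone. Hence the difference of two solutions solves a linear uniformly elliptic equation, and the comparison principle holds. By \cite{L1988}, bounded solutions with bounded right-hand side which vanish on a $C^2$ portion of the boundary are $C^{1,\alpha}$ up to that portion, with uniform estimates. Comparison with inscribed Wulff shapes shows that $Du\ne0$ on $\partial\Omega$. So $u$ is smooth up to $\partial\Omega$, and it belongs to $W^{2,2}(\Omega)$. We write
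$$g=H(Du)|_{\partial\Omega},\qquad\sigma=H(N)\cH^{n-1}|_{\partial\Omega},\qquad P_H(\Omega)=\sigma(\R^n),$$
and we extend $g$ and $N$ smoothly to a neighborhood of $\partial\Omega$. By homogeneity,
\begin{equation}\label{measure}
\Delta_Hu=g\sigma-\one_\Omega\,dx,\qquad\int g\,d\sigma=|\Omega| .
\end{equation}
For a smooth vector field $Y$, integrating the divergence of $(Y\cdot Du)DV(Du)-(V(Du)-u)Y$ gives the Rellich identity
\begin{equation}\label{rellich}
\frac12\int_{\partial\Omega}g^2\,Y\cdot\nu\,d\cH^{n-1}=\int_\Omega\Big(\partial_iV(Du)\,\partial_iY_j\,\partial_ju-(V(Du)-u)\dv Y\Big)dx .
\end{equation}

Suppose that $\Omega_\ez$ are open sets such that $\Omega_\ez\triangle\Omega$ lies within distance $O(\ez)$ of $\partial\Omega$, and let $u_\ez=u_{\Omega_\ez}$. Then
\begin{equation}\label{conv}
\|u_\ez-u\|_{L^\infty}=O(\ez)\qquad\text{and}\qquad u_\ez\to u\ \text{ in }W^{1,2}(\R^n).
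\end{equation}
The first assertion follows by comparison with the inner and outer parallel domains of $\Omega$, whose solutions are uniformly Lipschitz. The second follows from the first, the identity $\int2V(Du_\ez)=\int u_\ez$, and the uniform convexity of $V$.

\begin{defn}
A \emph{corrugation of size} $t\in(0,\frac14]$ of $\Omega$ consists of a field $X\in C_c^\infty(\R^n;\R^n)$ and a function $\theta$, smooth near $\supp X$, such that $X\cdot D\theta=0$ and, on $\partial\Omega\cap\supp X$,
$$|X\cdot N|\le t,\qquad\tfrac12\le|D\theta|\le2,\qquad|DH(N)\cdot D\theta|\le\tfrac14\min_{\mathbb S^{n-1}}H .$$
For small $\ez>0$ we set
$$\Psi_\ez(x)=x+\ez\sin\big(\theta(x)/\ez\big)X(x),\qquad\Omega_\ez=\Psi_\ez^{-1}(\Omega),$$
and we denote by $u_\ez$, $g_\ez$, $N_\ez$, $\sigma_\ez$ the objects attached to $\Omega_\ez$.
\end{defn}

Only the normal component of $X$ is small. Nevertheless,
$$D\Psi_\ez=\mathrm{Id}+\cos(\theta/\ez)\,X\otimes D\theta+O(\ez)$$
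has determinant $1+O(\ez)$, because $X\cdot D\theta=0$. So for small $\ez$ the map $\Psi_\ez$ is a diffeomorphism of $\R^n$, with bi-Lipschitz constants bounded independently of $\ez$. The normal $N_\ez$ points in the direction of
\begin{equation}\label{normal}
D\Psi_\ez^T\,(N\circ\Psi_\ez)=N+\cos(\theta/\ez)\,k+O(\ez),\qquad k:=(X\cdot N)D\theta .
\end{equation}

Since $DH(N)\cdot N=H(N)$, the definition forces the tangential part of $D\theta$ on $\partial\Omega\cap\supp X$ to have length at least $\kappa(H)>0$. Also $\theta\circ\Psi_\ez=\theta+O(\ez^2)$. The area formula therefore gives
$$\lim_{\ez\to0}P_H(\Omega_\ez)=\int_{\partial\Omega}\frac1{2\pi}\int_0^{2\pi}H(N+k\cos s)\,ds\,d\cH^{n-1}.$$
As $D^2H(\xi)$ is positive definite on $\xi^\perp$, there is $\kappa_0=\kappa_0(n,H)>0$ such that
\begin{equation}\label{gain}
\lim_{\ez\to0}P_H(\Omega_\ez)\ge P_H(\Omega)+\kappa_0\int(X\cdot N)^2\,d\sigma .
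\end{equation}

The next two lemmas describe the change in the Neumann data. It is essential that $t$ does not depend on $\Omega$.

\begin{lem}\label{pointwise}
For every $\delta\in(0,\frac14]$ there is $t=t(\delta,n,H)\in(0,\frac14]$ such that, for every corrugation of size $t$ and all small $\ez$,
$$|g_\ez/g-1|\le\delta\quad\text{on }\partial\Omega_\ez .$$
Moreover, $g_\ez\to g$ uniformly on compact subsets of $\partial\Omega\setminus\supp X$.
\end{lem}
\begin{proof}
The last assertion follows from \eqref{conv} and the $C^{1,\alpha}$ estimates. For the first, it remains to consider a sequence $x_\ez\in\partial\Omega_\ez$ converging to some $x_0\in\partial\Omega\cap\supp X$. We may assume that $\theta(x_\ez)/\ez\to\theta_0$ modulo $2\pi$. The domains $(\Omega_\ez-x_\ez)/\ez$ converge, smoothly on compact sets, to
$$O=\big\{y:N(x_0)\cdot y+a\big(\sin(\theta_0+D\theta(x_0)\cdot y)-\sin\theta_0\big)>0\big\},\qquad a=(X\cdot N)(x_0).$$
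The boundary of $O$ is a graph with universal $C^2$ bounds, and it lies in the slab $\{|N(x_0)\cdot y|\le2t\}$.

Let $\xi=Du(x_0)$, which is a positive multiple of $N(x_0)$. By \eqref{conv} and the $C^{1,\alpha}$ estimates, a subsequence of $u_\ez(x_\ez+\ez y)/\ez$ converges, locally in $C^1$ up to the boundary, to a function $v$. It satisfies $\Delta_Hv=0$ in $O$ and $v=0$ on $\partial O$, and $w=v-\xi\cdot y$ is bounded in $O$.

The function $w$ solves a linear uniformly elliptic equation in $O$, and $|w|\le2t|\xi|$ on $\partial O$. So $(|w|-2t|\xi|)_+$, extended by zero, is a bounded subsolution in $\R^n$ which vanishes on a half-space. By De Giorgi's oscillation lemma on large balls, it vanishes identically. Thus $|w|\le2t|\xi|$ in $O$.

By homogeneity, the $C^{1,\alpha}$ norm of $w$ in $O\cap B_1$ is at most $C(n,H)|\xi|$. Interpolation gives
$$|Dv(0)-\xi|\le C(n,H)\,t^{\alpha/(1+\alpha)}|\xi| .$$
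Since $g_\ez(x_\ez)\to H(Dv(0))$ and $g(x_\ez)\to H(\xi)$, the lemma follows if $t$ is small.
\end{proof}

We define the \emph{entropy} of $\Omega$ by
$$\mathcal E(\Omega)=\int g\log(g/\bc)\,d\sigma .$$
Its increase under a corrugation is of higher order than the increase of the perimeter.

\begin{lem}\label{entropy}
Let $\delta$ and $t$ be as in Lemma~\ref{pointwise}. Consider a corrugation of size $t$ such that $g\le\Lambda$ on $\partial\Omega\cap\supp X$. Then, as $\ez\to0$,
$$\mathcal E(\Omega_\ez)\le\mathcal E(\Omega)+3\delta\Lambda\big(P_H(\Omega_\ez)-P_H(\Omega)\big)+o(1).$$
\end{lem}
\begin{proof}
On $\partial\Omega_\ez$ put
$$m=\frac{g_\ez}g,\qquad E=1-\frac{DH(N)\cdot N_\ez}{H(N_\ez)} .$$
By convexity $E\ge0$, and $E=0$ outside $\supp X$. For every smooth $\varphi$ we have
\begin{equation}\label{three}
\begin{aligned}
\int\varphi\,(1-E)\,d\sigma_\ez&\to\int\varphi\,d\sigma,\\
\int\varphi\,g_\ez\,d\sigma_\ez&\to\int\varphi\,g\,d\sigma,\\
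\int\varphi\,g_\ez^2(1-E)\,d\sigma_\ez&\to\int\varphi\,g^2\,d\sigma .
\end{aligned}
\end{equation}
The first limit is the divergence theorem for a field $Y$ equal to $\varphi DH(N)$ near $\partial\Omega$. The second follows from \eqref{measure} and \eqref{conv}. The third follows from \eqref{conv} and \eqref{rellich}, with the same $Y$.

Let $d\lambda=g\,d\sigma_\ez$. Taking $\varphi=g$, $1$ and $1/g$ in the three lines of \eqref{three}, we see that the $\lambda$-integrals of $1-E$, $m$ and $m^2(1-E)$ all tend to $|\Omega|$. Hence
$$\int(m-1)\,d\lambda=-\int E\,d\lambda+o(1),\qquad\int(m-1)^2\,d\lambda=\int(1+m^2)E\,d\lambda+o(1).$$
Since $|m-1|\le\delta\le\frac14$, Taylor's formula gives $m\log m\le(m-1)+\frac{(m-1)^2}{2(1-\delta)}$. Therefore
$$\int m\log m\,d\lambda\le\Big(\frac{1+(1+\delta)^2}{2(1-\delta)}-1\Big)\int E\,d\lambda+o(1)\le3\delta\Lambda\int E\,d\sigma_\ez+o(1).$$
By the first line of \eqref{three}, $\int E\,d\sigma_\ez=P_H(\Omega_\ez)-P_H(\Omega)+o(1)$. By the second,
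$$\mathcal E(\Omega_\ez)=\int g_\ez\log(g/\bc)\,d\sigma_\ez+\int m\log m\,d\lambda=\mathcal E(\Omega)+\int m\log m\,d\lambda+o(1).\qedhere$$
\end{proof}

\section{Proof of Theorem~\ref{flex}}\label{sec:flex}
We call the situation of Theorem~\ref{flex}(3) the \emph{graph case}. In it, all domains will be normal graph domains of smooth functions $\rho$ with values in a fixed compact subinterval of $I$. Let $Z_0$ be the field $-\nu_\Sigma$, extended constantly along the normal lines. The projection of $\sigma$ to $\Sigma$ has the density
\begin{equation}\label{s}
s_\Omega=J\,\frac{H(N)}{N\cdot Z_0},
\end{equation}
where $J$ is the smooth positive Jacobian of the normal coordinates. This density is comparable to $1+|D\rho|$.

\begin{lem}\label{choice}
Let $\Omega$ be smooth and $t\in(0,\frac14]$. Let $F\subset O\subset\partial\Omega$, with $F$ compact and $O$ relatively open. There is a corrugation of size $t$ such that
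$$\partial\Omega\cap\supp X\subset O\qquad\text{and}\qquad\int(X\cdot N)^2\,d\sigma\ge\tfrac12t^2\sigma(F).$$
In the graph case, given $\eta'>0$, it can be chosen so that, for small $\ez$, $\Omega_\ez$ is the normal graph domain of a smooth $\rho_\ez$ and $s_{\Omega_\ez}\ge s_\Omega-\eta'$. Moreover, $\rho_\ez\to\rho$ uniformly, with bounded gradients.
\end{lem}
\begin{proof}
Near each $x_0\in F$ we choose a field $Z$ and a function $\theta$ such that
$$Z\cdot N>0,\qquad Z\cdot D\theta=0,\qquad|D\theta(x_0)|=1,\qquad DH(N(x_0))\cdot D\theta(x_0)=0 .$$
In general, take $Z\equiv DH(N(x_0))$ and $\theta$ linear. In the graph case take $Z=Z_0$, and let $\theta$ be constant along the normal lines. Then $D\theta(x_0)$ can be any vector orthogonal to $Z_0(x_0)$. Since $n\ge3$, we may choose it orthogonal to $DH(N(x_0))$ as well.

On all sufficiently small balls about $x_0$, the boundary lies in $O$, we have $\frac12\le|D\theta|\le2$, and $|DH(N)\cdot D\theta|$ is below any prescribed positive number. By Vitali's theorem, there are finitely many disjoint such balls and cutoffs $\chi_i$ supported in them, with $0\le\chi_i\le1$, such that the sets $\{\chi_i=1\}$ cover at least half of $\sigma(F)$. In the $i$th ball put $X=t\chi_iZ/(Z\cdot N)$. This proves the first assertion.

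In the graph case, $\Psi_\ez$ preserves each normal line and has derivative $1+O(\ez)$ along it. This gives the assertions on $\rho_\ez$. In \eqref{normal} we have $k\cdot Z_0=0$ and, by convexity,
$$H\big(N+\cos(\theta/\ez)k\big)\ge H(N)-t\,|DH(N)\cdot D\theta| .$$
So \eqref{s} yields $s_{\Omega_\ez}\ge s_\Omega-\eta'$, provided that first the balls and then $\ez$ are small enough.
\end{proof}

We call a smooth domain \emph{admissible} if $g>\bc$ on its boundary. Its \emph{defect} is
$$\mathcal D(\Omega)=\int(g-\bc)\,d\sigma=|\Omega|-\bc P_H(\Omega)>0 .$$
All our domains will lie compactly in a fixed ball $B$. Hence the admissible ones satisfy $P_H\le P_*:=|B|/\bc$.

\begin{prop}\label{stage}
Let $\Omega$ be admissible and let $\beta>0$. A finite number of successive corrugations from Lemma~\ref{choice} leads, through admissible domains, to a domain with defect at most $\beta$. Each corrugation may be applied with any sufficiently small $\ez$.
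\end{prop}
\begin{proof}
Choose $a>0$, then $\Lambda>2\bc$, then $\delta\in(0,\frac14]$, such that
$$2aP_*\le\frac\beta3,\qquad\frac{\mathcal E(\Omega)+2}{\log(\Lambda/2\bc)}\le\frac\beta3,\qquad3\delta\Lambda P_*\le1,\qquad(1-\delta)(\bc+a)>\bc .$$
Let $t=t(\delta,n,H)$. These numbers stay fixed. On the boundary of the current domain, let
$$F=\{\bc+2a\le g\le\Lambda/2\},\qquad O=\{\bc+a<g<\Lambda\}.$$
If $\sigma(F)\le\beta/(3\Lambda)$, we stop. Otherwise we apply the corrugation given by Lemma~\ref{choice}, and repeat.

For small $\ez$ the new domain is admissible. Indeed, by Lemma~\ref{pointwise}, $g_\ez\to g>\bc$ uniformly on the compact set $\{g\le\bc+a\}$, and elsewhere $g_\ez\ge(1-\delta)(\bc+a)-o(1)$.

By \eqref{gain}, each step increases $P_H$ by at least $\kappa_0t^2\beta/(12\Lambda)$ if $\ez$ is small. As $P_H\le P_*$, the procedure stops.

At the $j$th step we also require the error $o(1)$ in Lemma~\ref{entropy} to be at most $2^{-j}$. The entropy of the final domain is then at most $\mathcal E(\Omega)+3\delta\Lambda P_*+1\le\mathcal E(\Omega)+2$. Since the integrand of the entropy is positive, the final domain satisfies
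$$\int(g-\bc)\,d\sigma\le2aP_*+\Lambda\sigma(F)+\int_{\{g>\Lambda/2\}}g\,d\sigma\le\frac{2\beta}3+\frac{\mathcal E(\Omega)+2}{\log(\Lambda/2\bc)}\le\beta.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flex}]
By \eqref{short}, $\Omega_0$ is admissible. We apply Proposition~\ref{stage} repeatedly, with $\beta\to0$, and list all the intermediate domains as $\Omega_j=\Phi_j(\Omega_0)$. Here $\Phi_0=\mathrm{id}$, and $\Phi_{j+1}=\Psi_\ez^{-1}\circ\Phi_j$ for the corrugation applied to $\Omega_j$. Write $u_j$, $g_j$, $\sigma_j$, $\rho_j$ for the associated objects. Then
\begin{equation}\label{defect}
g_j>\bc,\qquad\liminf_{j\to\infty}\mathcal D(\Omega_j)=0 .
\end{equation}

\emph{Step 1: choice of the frequencies.} Once $\Omega_j$ is constructed, there is $r_j>0$ with the following property. If $\Phi$ is a homeomorphism with $\sup|\Phi-\Phi_j|\le r_j$, then $\Omega=\Phi(\Omega_0)$ satisfies
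\begin{equation}\label{semi}
\begin{gathered}
P_H(\Omega)\ge P_H(\Omega_j)-2^{-j},\qquad P(\Omega)\ge P(\Omega_j)-2^{-j},\\
\cH^{n-1}_{2^{-j}}(\partial\Omega)\le P(\Omega_j)+2^{-j}.
\end{gathered}
\end{equation}
Here $P$ is the Euclidean perimeter, and $\cH^{n-1}_{2^{-j}}$ is the Hausdorff premeasure at scale $2^{-j}$. Indeed, $\Omega\triangle\Omega_j$ and $\partial\Omega$ lie within distance $r_j$ of $\partial\Omega_j$. The first two inequalities thus follow from lower semicontinuity. The third holds because an open cover of $\partial\Omega_j$ also covers a neighborhood of it.

Functions which tend to $0$ uniformly, with bounded Lipschitz constants, tend to $0$ in $\|\cdot\|_\omega$. This applies to the changes of $\Phi_j$, $\Phi_j^{-1}$ and $\rho_j$ as $\ez\to0$. It also applies to the change of $u_j$, by \eqref{conv}, Lemma~\ref{pointwise} and the maximum principle for the derivatives of $u_\ez$. We may therefore choose each $\ez$ so small that
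\begin{gather*}
\|\Phi_{j+1}-\Phi_j\|_\omega+\|\Phi_{j+1}^{-1}-\Phi_j^{-1}\|_\omega\le2^{-j-1}\min\{\eta,r_0,\dots,r_j\},\\
\|u_{j+1}-u_j\|_\omega+\|u_{j+1}-u_j\|_{W^{1,2}}\le2^{-j},
\end{gather*}
and, in the graph case,
\begin{equation}\label{graphs}
\|\rho_{j+1}-\rho_j\|_\omega\le2^{-j-1}\eta,\qquad s_{\Omega_{j+1}}\ge s_{\Omega_j}-2^{-j}.
\end{equation}
Then $\Phi_j$ converges to a homeomorphism $\Phi$ with the required bound, and $\Omega=\Phi(\Omega_0)$ satisfies \eqref{semi} for every $j$. Decreasing the $r_j$ if necessary, we also have $\one_{\Omega_j}\to\one_\Omega$ in $L^1$. The functions $u_j$ converge, uniformly and in $W^{1,2}$, to a continuous $u$ with $\|u\|_\omega<\infty$. It vanishes outside $\Omega$, so $u\in W^{1,2}_0(\Omega)$.

\emph{Step 2: the equation.} By \eqref{measure}, the measures $g_j\sigma_j$ converge weakly to $\lambda=\Delta_Hu+\one_\Omega\,dx$, whose total mass is $|\Omega|$. Since $g_j>\bc$, lower semicontinuity shows that $\Omega$ has finite perimeter and that
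$$\lambda\ge\bc\,H(-\nu)\cH^{n-1}|_{\partial^*\Omega}.$$
On the other hand, \eqref{semi} and \eqref{defect} give
$$\bc P_H(\Omega)\ge\limsup_{j\to\infty}\big(|\Omega_j|-\mathcal D(\Omega_j)\big)=|\Omega| .$$
Hence the two measures coincide. This is \eqref{wulff}, and (1) follows.

\emph{Step 3: the boundary.} By \eqref{semi},
$$\cH^{n-1}(\partial\Omega)\le\liminf_{j\to\infty}P(\Omega_j)\le P(\Omega)=\cH^{n-1}(\partial^*\Omega),$$
so $\cH^{n-1}(\partial\Omega\setminus\partial^*\Omega)=0$. For $x\in\partial\Omega$ and $r<1$ we have $u\le C\omega(4r)$ in $B_{4r}(x)$. Testing \eqref{wulff} with a cutoff and using Caccioppoli's inequality, we get
$$\lambda(B_r(x))\le\frac Cr\int_{B_{2r}(x)}|Du|\,dx+Cr^n\le Cr^{n-2}\omega(4r).$$
Running the construction with the smaller modulus $\omega(\cdot/4)$ gives (2).

Finally, consider the graph case. By \eqref{graphs}, $\rho_j$ converges uniformly to some $\rho$ with $\|\rho-\rho_0\|_\omega\le\eta$, and $\Omega$ is its normal graph domain. The functions $s_{\Omega_j}-2^{1-j}$ increase with $j$, and their integrals are at most $P_*$. By monotone convergence, the $s_{\Omega_j}$ have a common integrable majorant, and hence so do the $|D\rho_j|$. The Dunford--Pettis theorem gives $\rho\in W^{1,1}(\Sigma)$, which proves (3).
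\end{proof}

\begin{rem}\label{necessary}
Suppose that homeomorphisms $\Phi_j$ tend uniformly to the identity, and that the domains $\Phi_j(\Omega_0)$ satisfy Theorem~\ref{flex}(1) with the same constant $\bc$. By \eqref{measure}, \eqref{conv} and lower semicontinuity, $g\sigma\ge\bc\sigma$ on $\partial\Omega_0$. Hence $\bc\le\min_{\partial\Omega_0}H(Du_{\Omega_0})$.
\end{rem}

\appendix
\section{Proof of Theorem~\ref{classical}}
Here $H=|\cdot|$. For a bounded open set $U$, let $v\geq0$ minimize
$$\int\Big(\frac12|Dv|^2-v\Big)dx+\frac{\bc^2}2|\{v>0\}|\qquad\text{in }W^{1,2}_0(U).$$
We use the following facts from the theory of Alt and Caffarelli \cite{AC1981}. For the version with a source term see \cite[Section 2]{GS1996}, and for analyticity see \cite{KN1977}.
\begin{itemize}
\item[(i)] The function $v$ is continuous in $U$, and $-\Delta v=1$ in $\{v>0\}$. Up to an $\cH^{n-1}$-null set, $U\cap\partial\{v>0\}$ is a relatively open analytic hypersurface $\Gamma$. The set $\{v>0\}$ lies on one side of $\Gamma$, and $v$ is smooth up to $\Gamma$ with $|Dv|=\bc$ there. In $U$, one has $\Delta v+\one_{\{v>0\}}\,dx=\bc\,\cH^{n-1}|_\Gamma$.
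\item[(ii)] If $B_r(x)\subset U$ and $v(x)=0$, then the mean of $v$ over $B_r(x)$ is at most $C(n)(\bc r+r^2)$.
\item[(iii)] There is $\kappa=\kappa(n)>0$ such that, if $r\le\kappa\bc$ and $v\le\kappa\bc r$ in $B_r(x)$, then $v=0$ in $B_{r/2}(x)$. The proof uses only competitors lying between $0$ and $v$, so the ball need not be contained in $U$.
\end{itemize}
Recall also that, for any bounded open set $O$, the distribution $\Delta u_O+\one_O\,dx$ is a nonnegative measure. This follows by testing with $\varphi\min\{u_O/s,1\}$ and letting $s\to0$.

\begin{proof}[Proof of Theorem~\ref{classical}]
Enlarging $F$, we may assume that it is connected and nonempty. Fix a smooth domain $\Omega_1$ with $F\subset\Omega_1\Subset\Omega_0$. Let $\bc$ be small and put $\bc'=\kappa'\bc$, where $\kappa'=\kappa'(n)$ is small. Apply Theorem~\ref{flex} to a smooth domain slightly larger than $\Omega_1$. This gives a domain $U$, with $\Omega_1\subset U\subset\Omega_0$, such that $u_U$ is continuous and
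$$\Delta u_U=\bc'\cH^{n-1}|_{\partial^*U}-\one_U\,dx,\qquad\cH^{n-1}(\partial U\setminus\partial^*U)=0 .$$
Let $v$ be a minimizer in $U$. Then $0\le v\le u_U$, so $v$ is continuous in $\R^n$.

Comparing energies gives $\|D(v-u_U)\|_{L^2}^2\le\bc^2|\Omega_0|$. Also $u_U\ge u_{\Omega_1}$, which is bounded below near $F$. Thus (ii), applied with a small fixed $r$, shows that $v>0$ on $F$ if $\bc$ is small enough.

Let $y\in\partial^*U$. The proof of \eqref{growth} works in every dimension, and gives $v\le u_U\le C(n)(\bc'r+r^2)$ in $B_r(y)$ for small $r$. If $\kappa'$ is small, (iii) shows that $v$ vanishes near $y$. Therefore
\begin{equation}\label{contact}
\overline{\{v>0\}}\cap\partial U\subset\partial U\setminus\partial^*U .
\end{equation}

We claim that the measure $\lambda=\Delta v+\one_{\{v>0\}}\,dx\geq0$ does not charge $\partial U$. Let $w=u_U-v\ge0$. Test the measure $\Delta w$ with $\varphi(1-w/s)_+$, where $\varphi\ge0$, and let $s\to0$. This shows that $\Delta w$ is nonnegative on $\{w=0\}$, a set which contains $\partial U$. Hence $\lambda|_{\partial U}\le\bc'\cH^{n-1}|_{\partial^*U}$. As $\lambda$ is supported in $\overline{\{v>0\}}$, \eqref{contact} proves the claim. By (i), $\lambda=\bc\,\cH^{n-1}|_\Gamma$ in $\R^n$.

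Let $\Omega$ be the component of $\{v>0\}$ which contains $F$, and put $u=v\one_\Omega$ and $S=\partial\Omega\setminus\Gamma$. The set $S$ is compact, and $\cH^{n-1}(S)=0$ by (i) and \eqref{contact}. Since $\lambda$ is finite, $\Omega$ has finite perimeter.

Finally, $\lambda$ is the sum of the nonnegative measures $\Delta u+\one_\Omega\,dx$ and $\Delta(v-u)+\one_{\{v>0\}\setminus\Omega}\,dx$. So the first of these is concentrated on $\Gamma$. Near a point of $\Gamma\cap\partial\Omega$ we have $u=v$. Hence $\Delta u+\one_\Omega\,dx=\bc\,\cH^{n-1}|_{\Gamma\cap\partial\Omega}$, which is \eqref{weak}.
\end{proof}

\end{document}
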